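\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Hc}{\mathcal H}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{The product cycle on the moduli space of abelian varieties and a period of a cusp form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Iribar L\'opez proved that $[\Ac_1\times\Ac_{g-1}]$ is not tautological for $g=12$ and for even $g\geq 16$, by reduction to theorems on bielliptic curves. We give a direct and elementary proof, which works in cohomology for $g=6$ and for every $g\geq 8$. We pull the class back to an explicit real orbifold on which the Hodge bundle is flat, and detect it there by the integral $\int_0^\infty f(iy)\,y\,dy$ of a cusp form $f$ of weight $2g$.
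\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Moduli of abelian varieties}

A point $\tau=X+iY$ of the Siegel upper half space $\Hc_g$ determines an abelian variety and the hermitian form of a principal polarization on it,
$$
A_\tau=\C^g/(\Z^g+\tau\Z^g)\,,\qquad H(w,w')=w^tY^{-1}\overline{w'}\,.
$$
This identifies the moduli stack $\Ac_g$ of complex principally polarized abelian varieties with $[\Hc_g/\Sp_{2g}(\Z)]$, see \cite[Chapter 8]{BL04}. The Hodge bundle $\mathbb E$ has fiber $\operatorname{Lie}(A_\tau)^\vee$ at $\tau$. Its Chern classes $\lambda_1,\ldots,\lambda_g$ generate the \emph{tautological ring} $\mathsf R^*(\Ac_g)$ of van der Geer \cite{vdG99}, a subring of the rational Chow ring $\CH^*(\Ac_g)$.

\subsection{The product cycle}

The product morphism
$$
\iota:\Ac_1\times\Ac_{g-1}\longrightarrow\Ac_g
$$
is finite and unramified. Its fiber over $A_\tau$ is the set of elliptic subgroups $E\subset A_\tau$ on which the polarization has degree $1$. Its pullback to $\Hc_g$ is the disjoint union, indexed by the cosets of $\Sp_2(\Z)\times\Sp_{2g-2}(\Z)$, of the translates of
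$$
\Hc_1\times\Hc_{g-1}=\{\tau_{12}=\cdots=\tau_{1g}=0\}\,.
$$
We write $[\Ac_1\times\Ac_{g-1}]=\iota_*(1)\in\CH^{g-1}(\Ac_g)$.

\begin{thm}\label{thm: main}
Let $g=6$ or $g\geq 8$. The image of $[\Ac_1\times\Ac_{g-1}]$ in $H^{2g-2}(\Ac_g,\C)$ is not a polynomial in the $\lambda$ classes. In particular,
$$
[\Ac_1\times\Ac_{g-1}]\notin\mathsf R^{g-1}(\Ac_g)\,.
$$
\end{thm}

The case $g=6$ is due to Canning, Oprea and Pandharipande \cite{COP}, whose proof uses an excess intersection calculation and the structure of the tautological ring of $\mathcal M_6^{ct}$. For $g=12$ and even $g\geq16$, the statement in Chow is the theorem of Iribar L\'opez \cite[Theorem 2]{IL24}, and our purpose is to give a simpler proof of that result. His argument passes by Hecke correspondences to a second Noether-Lefschetz cycle, and then by the Torelli morphism to the bielliptic locus in $\mathcal M_g$. It concludes with the theorems of van Zelm \cite{vZ18} and of Arena, Canning, Clader, Haburcak, Li, Mok and Tamborini \cite{ACHLMT24} that this locus is not tautological. These rest in turn on admissible covers, the K\"unneth decomposition of tautological classes, and the Hodge theory of $\overline{\mathcal M}_{1,g-1}$.

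None of these tools is needed below. The proof uses Stokes' theorem, Poincar\'e duality, the bound for the shortest vector of a plane lattice, and the $q$-expansions of $\Delta$, $E_4$ and $E_6$.

\begin{rmk}
The range in Theorem \ref{thm: main} is the one expected in \cite[Section 1.6]{COP}. The cases $g=8,10,14$ and odd $g\geq 9$ appear to be new. In cohomology the range cannot be enlarged: for $g=2,3,4,5,7$ the class is a multiple of $\lambda_{g-1}$, by the modularity theorem of Garc\'ia, Greer and Iribar L\'opez \cite{GGI26}, also proved by Yao \cite{Y26}. We make no use of modularity.
\end{rmk}

\subsection{A period formula}

For $g\geq4$ we construct an oriented real orbifold $M$ and a smooth map $\Phi:M\to\Ac_g$ such that $\Phi^*\mathbb E$ is flat. All tautological classes of positive degree then vanish on $M$, and the product cycle is detected by the following formula.

\begin{thm}\label{thm: period}
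Let $g\geq 4$ and let $f$ be a cusp form of weight $2g$ for $\SL_2(\Z)$. There is a closed, compactly supported form $\eta_f$ on $M$ such that
$$
\int_M\Phi^*[\Ac_1\times\Ac_{g-1}]\wedge\eta_f=\pm\frac12\int_0^\infty f(iy)\,y\,dy\,.
$$
\end{thm}

The orbifold $M$ is a family of abelian varieties close to a degeneration of torus rank $2$. It fibers over the modular curve with compact fibers, and it meets the product locus only above the imaginary axis.

The closest earlier work in method is that of Petersen \cite{P16}, who showed that the product locus in $\Ac_2$ gives nonzero classes with coefficients in certain local systems. The idea of testing the product locus at the boundary, where it becomes a modular symbol, comes from there. Special cycles at the boundary of orthogonal locally symmetric spaces are studied in a similar spirit by Funke and Millson \cite{FM08}. The form $\eta_f$ is built from the differential and the integral of Eichler and Shimura \cite{E57,S59}, and the flatness of the Hodge bundle for the Siegel parabolic subgroup is classical. What we add is the family $M$ and the computation on it.

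\subsection{Plan of the paper}

Section \ref{section: M} constructs $M$ and $\Phi$. Section \ref{section: intersection} determines the pullback of the product locus. Section \ref{section: period} computes the integral and proves both theorems.

Cohomology is de Rham cohomology with complex coefficients. Orbifolds can be avoided by passing to level $3$ covers, which multiplies all integrals by the degree of the cover. We work over $\C$. The statement in Chow then follows over every algebraically closed field of characteristic $0$, since a rational equivalence is defined over a finitely generated subfield, and such a field embeds in $\C$.

\section{The orbifold \texorpdfstring{$M$}{M} and the map \texorpdfstring{$\Phi$}{Phi}}\label{section: M}

\subsection{The orbifold}

From now on $g\geq4$. Let $\eps_1,\ldots,\eps_g$ be the standard basis of $\R^g$, and set
$$
K=\R\eps_3\oplus\cdots\oplus\R\eps_g\,,\qquad
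S=\{X\in\operatorname{Sym}_{g\times g}(\R) : X_{jk}=0\text{ for all }j,k\geq3\}\,.
$$
Let $\Gamma$ be the set of pairs $\sigma=(U,B)$ of integer $g\times g$ matrices with
$$
U=\begin{pmatrix}\gamma&0\\ *&1_{g-2}\end{pmatrix},\qquad
\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\SL_2(\Z)\,,\qquad B\in S\,.
$$
Each such $U$ fixes $K$ pointwise, so the matrices $\left(\begin{smallmatrix}U^{-t}&BU\\0&U\end{smallmatrix}\right)$ form a subgroup of $\Sp_{2g}(\Z)$, which we identify with $\Gamma$. It acts on $\Hc_g$ by $\sigma\tau=U^{-t}\tau U^{-1}+B$, and the isomorphism $A_\tau\to A_{\sigma\tau}$ is induced by $w\mapsto U^{-t}w$.

Let $F$ be the space of pairs $(W,X)$, where $W\subset\R^g$ is a plane complementary to $K$ and $X\in S$. The plane $W$ has a unique basis of the form
$$
\eps_1+u\,,\quad \eps_2+v\qquad(u,v\in K)\,,
$$
and we use $(u,v,X)$ as coordinates on $F$.

\begin{defn}
Let $D=\Hc_1\times F$ and $M=[D/\Gamma]$, where
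$$
\sigma(z,W,X)=(\gamma z,\;UW,\;U^{-t}XU^{-1}+B)\,.
$$
\end{defn}

The subgroup $\{\gamma=1\}$ acts properly on $F$ with compact quotient: $U$ translates $(u,v)$ by arbitrary integer vectors, and $B$ translates $X$ by arbitrary integer points of $S$. Hence $M$ is an orbifold, and the projection $M\to[\Hc_1/\SL_2(\Z)]$ is proper. The action of $\Gamma$ extends to the connected group obtained by allowing real entries in $U$ and $B$, so it preserves orientation. We fix an orientation of $M$.

\subsection{The map to \texorpdfstring{$\Ac_g$}{Ag}}

We use the same letter for a symmetric matrix and for the associated quadratic and bilinear forms. Define a positive definite form on $K$ and a smooth positive function on $\Hc_1$ by
$$
Q(k)=k_3^2+(k_3-k_4)^2+\cdots+(k_{g-1}-k_g)^2+k_g^2\,,\qquad
\rho(z)=2\Big(\sum_{(r,s)\in\Z^2\smallsetminus\{0\}}|r-zs|^{-4}\Big)^{1/2}.
$$
For $(z,W,X)\in D$, let $Y=Y_{z,W}$ be the positive definite form on $\R^g$ given by
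\begin{equation}\label{eqn: Y}
Y(x)=\rho(z)\,|x_1-zx_2|^2+Q(x_K)\,,
\end{equation}
where $x_K$ is the projection of $x$ to $K$ along $W$.

\begin{lem}\label{lem: Y}
The following hold.
\begin{enumerate}
\item[a)] The map $D\to\Hc_g$, $(z,W,X)\mapsto X+iY_{z,W}$, is $\Gamma$-equivariant.
\item[b)] $Y(x)\geq2$ for every nonzero $x\in\Z^g$.
\item[c)] If $\Z^g=\Z e\oplus N$ is a $Y$-orthogonal decomposition, then $\eps_3,\ldots,\eps_g\in N$.
\end{enumerate}
\end{lem}

\begin{proof}
a) The identity
$$
(ax_1+bx_2)-\gamma z\cdot(cx_1+dx_2)=\frac{x_1-zx_2}{cz+d}
$$
shows that $\rho(\gamma z)=|cz+d|^2\rho(z)$. It then shows that the first term of \eqref{eqn: Y} is unchanged when $(z,W,x)$ is replaced by $(\gamma z,UW,Ux)$. The second term is unchanged because $U$ fixes $K$ pointwise.

b) If $(x_1,x_2)\neq(0,0)$, then $\rho(z)\geq2|x_1-zx_2|^{-2}$ by the definition of $\rho$. Otherwise $Y(x)=Q(x)$, which is a positive even integer.

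c) For $j\geq 3$ we have $Y(\eps_j)=2$, so by b) the vector $\eps_j$ lies in one of the two summands. Since $Y(\eps_j,\eps_{j+1})=-1$, the vectors $\eps_3,\ldots,\eps_g$ all lie in the same summand. There are at least two of them, so that summand is $N$.
\end{proof}

By a) we obtain a smooth map $\Phi:M\to\Ac_g$.

\begin{lem}\label{lem: flat}
For every $j>0$ we have $\Phi^*\lambda_j=0$ in $H^{2j}(M,\C)$.
\end{lem}

\begin{proof}
The bundle $\Phi^*\mathbb E^\vee$ is the quotient of $D\times\C^g$ by $\Gamma$, which acts on $\C^g$ through the constant matrices $U^{-t}$. So it has a flat connection, whose Chern forms are zero.
\end{proof}

\section{Intersection with the product locus}\label{section: intersection}

Let $\Gamma_0=\Gamma\cap(\Sp_2(\Z)\times\Sp_{2g-2}(\Z))$ be the subgroup in which $U$ and $B$ are block diagonal with blocks of sizes $1$ and $g-1$, and let
$$
D_0=\{\re z=0\,,\ u=0\,,\ X_{12}=\cdots=X_{1g}=0\}\subset D\,.
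$$

\begin{prop}\label{prop: fiber product}
The map $\Phi$ is transverse to $\iota$, and their fiber product is $Z=[D_0/\Gamma_0]$.
\end{prop}

\begin{proof}
Since $(\eps_1)_K=-u$ and $(\eps_2)_K=-v$, formula \eqref{eqn: Y} gives
$$
Y_{12}=-\rho(z)\re z+Q(u,v)\,,\qquad Y_{1j}=-Q(u,\eps_j)\quad(j\geq3)\,.
$$
As $Q$ is nondegenerate, the functions $X_{1j},Y_{1j}$ with $j\geq2$ cut out $D_0$ and have independent differentials along it. Thus $D_0$ is the transverse preimage of $\Hc_1\times\Hc_{g-1}$. It remains to see that every other translate of $\Hc_1\times\Hc_{g-1}$ which meets the image of $D$ is a translate by $\Gamma$.

Take a point of $D$ with image $\tau=X+iY$, and an elliptic subgroup $E\subset A_\tau$ of degree $1$. We must move them by $\Gamma$ so that the lattice $L\subset\Z^g+\tau\Z^g$ of $E$ becomes $\Z\eps_1+\Z\tau\eps_1$.

The lattice $L$ spans a complex line, in which it has covolume $1$ for the metric $H$. A shortest nonzero vector $\ell\in L$ therefore satisfies Hermite's bound $H(\ell,\ell)\leq2/\sqrt3<2$. On the other hand, for $m,e\in\Z^g$ with $e\neq0$, Lemma \ref{lem: Y} b) gives
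$$
H(m+\tau e,m+\tau e)=(m+Xe)^tY^{-1}(m+Xe)+Y(e)\geq2\,.
$$
Hence $\ell\in\Z^g$. Complete $\ell$ to a basis $\ell,\ m+\tau e$ of $L$, with the sign chosen so that
$$
1=\im H(m+\tau e,\ell)=\ell^te\,.
$$
Since $m+\tau e\in\C\ell$, taking imaginary parts gives $Ye\in\R\ell$. So the decomposition
$$
\Z^g=\Z e\oplus\{x\in\Z^g:\ell^tx=0\}
$$
is $Y$-orthogonal, and Lemma \ref{lem: Y} c) shows that $\ell=(\ell_1,\ell_2,0,\ldots,0)^t$.

Let $e'=(e_3,\ldots,e_g)^t$. Because $\ell_1e_1+\ell_2e_2=1$, the matrix
$$
U=\begin{pmatrix}\ell_1&\ell_2&0\\-e_2&e_1&0\\-\ell_1e'&-\ell_2e'&1_{g-2}\end{pmatrix}
$$
defines an element $(U,0)\in\Gamma$ with $Ue=\eps_1$ and $U^{-t}\ell=\eps_1$. After applying it, we have $\ell=e=\eps_1$. Now apply $(1,B)$, where $B\in S$ has first row and first column $m$, and zeros elsewhere. This makes $m=0$, so that $L=\Z\eps_1+\Z\tau\eps_1$.
\end{proof}

The map $Z\to M$ is proper, as a base change of $\iota$. Its normal bundle is complex, so $Z$ is oriented. Poincar\'e duals are compatible with transverse pullback \cite[Section 6]{BT82}, which here means that
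\begin{equation}\label{eqn: duality}
\int_M\Phi^*[\Ac_1\times\Ac_{g-1}]\wedge\eta=\pm\int_Z\eta
\end{equation}
for every closed form $\eta$ on $M$ with compact support and of degree $\dim Z=2g-1$.

On $D_0$ we use the coordinate $y=\im z$, together with the $2g-2$ coordinates
$$
v_3,\ldots,v_g\,,\quad X_{11}\,,\quad X_{22},X_{23},\ldots,X_{2g}\,.
$$
Let $C\subset F$ be the unit cube in the latter. Every element of $\Gamma_0$ has $\gamma=\pm1$. In the index $2$ subgroup where $\gamma=1$, the matrix $U$ translates $v$ by an arbitrary integer vector, $B$ translates the listed entries of $X$ by arbitrary integers, and $y$ is fixed. This subgroup therefore acts freely on $D_0$, with fundamental domain $i\R_{>0}\times C$, and
\begin{equation}\label{eqn: cube}
\int_Z\eta=\pm\frac12\int_{i\R_{>0}\times C}\eta\,.
\end{equation}

\section{Period computations}\label{section: period}

\subsection{The closed form attached to a cusp form}

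For $z\in\Hc_1$ and $(W,X)\in F$, let
$$
n=z(\eps_1+u)+(\eps_2+v)
$$
be the unique vector of $W\otimes\C$ whose first two coordinates are $(z,1)$. Keeping $z$ fixed and differentiating along $F$ only, define
$$
\alpha(z)=dn_3\wedge\cdots\wedge dn_g\wedge d(Xn)_1\wedge\cdots\wedge d(Xn)_g\,.
$$
This is a closed $(2g-2)$-form on $F$, and it is a polynomial in $z$. Fix a cusp form $f$ of weight $2g$ for $\SL_2(\Z)$.

\begin{lem}\label{lem: omega}
The form $\omega=f(z)\,dz\wedge\alpha(z)$ on $D$ is closed and $\Gamma$-invariant. Its restriction to $D_0$ is
\begin{equation}\label{eqn: restriction}
-f(iy)\,y\,dy\wedge dv_3\wedge\cdots\wedge dv_g\wedge dX_{11}\wedge dX_{22}\wedge dX_{23}\wedge\cdots\wedge dX_{2g}\,.
\end{equation}
\end{lem}

\begin{proof}
It is closed because $f(z)\alpha(z)$ is holomorphic in $z$ and closed along $F$.

An element $\sigma=(U,B)$ replaces $z$ by $\gamma z$ and the pair $(n,Xn)$ by
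$$
(cz+d)^{-1}\big(Un,\;U^{-t}Xn+BUn\big)\,.
$$
Since $n_1=z$ and $n_2=1$ are constant along $F$, the $2g-2$ factors of $\alpha(z)$ are transformed by $(cz+d)^{-1}$ times a block triangular matrix with diagonal blocks $1_{g-2}$ and $U^{-t}$. As $\det U=1$, we obtain
$$
\sigma^*\alpha(\gamma z)=(cz+d)^{2-2g}\alpha(z)\,.
$$
This cancels the factor in $f(\gamma z)\,d(\gamma z)=(cz+d)^{2g-2}f(z)\,dz$, so $\omega$ is invariant.

On $D_0$ we have $z=iy$, $n_j=v_j$ for $j\geq3$, and
$$
Xn=\Big(zX_{11},\;X_{22}+\sum_{j\geq3}X_{2j}v_j,\;X_{23},\;\ldots,\;X_{2g}\Big)^t.
$$
The sum does not contribute to the wedge product, and $z\,dz=-y\,dy$. This gives \eqref{eqn: restriction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: period}]
We subtract an exact form from $\omega$ to make its support compact. The Eichler integral
$$
\varphi=\int_{i\infty}^z f(s)\,\alpha(s)\,ds
$$
is a $(2g-2)$-form on $D$ with $d\varphi=\omega$. Since $f$ is a cusp form and $\alpha$ is a polynomial, $\varphi$ tends to $0$ exponentially as $\im z\to\infty$, uniformly when $\re z$ and $(u,v,X)$ are bounded. The subgroup $\Gamma_\infty=\{c=0\}$ of $\Gamma$ fixes $i\infty$, so by the transformation rules in the last proof it preserves $\varphi$.

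The quotient of $\{\im z>1\}\subset D$ by $\Gamma_\infty$ is an open subset of $M$. Choose a smooth function $\chi(\im z)$ which is $0$ for $\im z\leq2$ and $1$ for $\im z\geq3$. Then $\chi\varphi$ extends by zero from this open subset to a form $\psi$ on $M$. Set
$$
\eta_f=\omega-d\psi\,.
$$
This form is closed and vanishes over a neighborhood of the cusp of the modular curve. Since $M$ is proper over that curve, $\eta_f$ has compact support.

For $T>3$, let $Z_T$ be the compact part of $Z$ where $1/T\leq y\leq T$. By Stokes' theorem,
$$
\int_{Z_T}d\psi=\pm\frac12\Big(\int_{\{iT\}\times C}\psi-\int_{\{i/T\}\times C}\psi\Big)\,.
$$
Fix $\sigma\in\Gamma$ with $\gamma z=-1/z$. As $\psi$ is $\Gamma$-invariant, the two terms are integrals of $\varphi$ over $\{iT\}\times C$ and $\{iT\}\times\sigma C$. The compact sets $C$ and $\sigma C$ do not depend on $T$, so both terms tend to $0$ as $T\to\infty$. By \eqref{eqn: cube} and \eqref{eqn: restriction},
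$$
\int_Z\eta_f=\lim_{T\to\infty}\int_{Z_T}\omega=\pm\frac12\int_0^\infty f(iy)\,y\,dy\,,
$$
and \eqref{eqn: duality} finishes the proof.
\end{proof}

\subsection{A nonzero period}

Recall from \cite[Chapter VII]{Se73} the modular forms
$$
\Delta=q\prod_{k\geq1}(1-q^k)^{24}\,,\qquad
E_4=1+240\sum_{k\geq1}\frac{k^3q^k}{1-q^k}\,,\qquad
E_6=1-504\sum_{k\geq1}\frac{k^5q^k}{1-q^k}
$$
of weights $12$, $4$ and $6$, where $q=e^{2\pi iz}$. The first two are positive on the imaginary axis. The function $E_6(iy)$ is strictly increasing, and it vanishes at $y=1$ because $E_6(i)=i^6E_6(i)$. So it is positive for $y>1$.

\begin{proof}[Proof of Theorem \ref{thm: main}]
Take the cusp form of weight $2g$
$$
f=\begin{cases}
\Delta E_4^{(g-6)/2}&\text{if $g\geq6$ is even,}\\
\Delta E_6E_4^{(g-9)/2}&\text{if $g\geq9$ is odd.}
\end{cases}
$$
Then $f(iy)>0$ for $y>1$. Using $f(i/y)=(-1)^gy^{2g}f(iy)$ on the interval $(0,1)$, we find
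$$
\int_0^\infty f(iy)\,y\,dy=\int_1^\infty f(iy)\big(y+(-1)^gy^{2g-3}\big)\,dy\,.
$$
The last integrand has sign $(-1)^g$ for all $y>1$, so the integral is not zero. By Theorem \ref{thm: period}, the class $\Phi^*[\Ac_1\times\Ac_{g-1}]\in H^{2g-2}(M,\C)$ is nonzero. By Lemma \ref{lem: flat}, every polynomial in the $\lambda$ classes of that degree pulls back to zero.
\end{proof}

\end{document}
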